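\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}{Remark}[section]
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\Rsec}{{\mathcal R}}
\newcommand{\Rscal}{{\mathcal R}^{\rm scal}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ah}{\hat A}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Spaces of positively curved metrics on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
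\maketitle

\begin{abstract}
Let $n+k+1$ be divisible by four. We prove that the $k$-th homotopy group of
the space of metrics of positive sectional curvature on $S^n$ is infinite if
$n$ is large compared with $k$, and for every $n\ge 6$ if $k\le 3$. The classes
are detected by the Dirac operator and do not come from diffeomorphisms. In
particular, the moduli space of positively curved metrics has infinitely many
components for $S^{4\ell-1}$, $\ell\ge2$, and for every homotopy $7$-sphere,
including all $S^3$-bundles over $S^4$ with Euler class one.
\end{abstract}

\section{Introduction}

In 1956 Milnor \cite{M} found exotic spheres among the total spaces $M_{m,1}$
of the $S^3$-bundles over $S^4$ with Euler class one. Eells and Kuiper
\cite{EK} sorted these into diffeomorphism types with their invariant
$\mu\in\Q/\Z$. After Grove and Ziller \cite{GZ} had put nonnegative curvature
on every $S^3$-bundle over $S^4$, Crowley and Escher \cite{CE} classified the
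total spaces for all Euler classes. The classification shows that one manifold
can be the total space of infinitely many bundles, and so can carry infinitely
many Grove--Ziller metrics. Dessai \cite{De} and Goodman \cite{Go} showed that
these lie in infinitely many components of the moduli space of nonnegatively
curved metrics. Their tool was the lift of $\mu$ due to Kreck and Stolz
\cite{KS}, who had used it to find Aloff--Wallach spaces with disconnected
moduli spaces of positive curvature.

Very recently He, Liu and Yau \cite{HLY} constructed positive sectional
curvature on all homotopy $7$-spheres, and their method has been carried to
further exotic spheres in \cite{DHZ}, \cite{CDZ}, \cite{GG1} and \cite{GG2}.
With existence settled for Milnor's bundles, one can ask for the topology of the
space of all positively curved metrics. This question is already of interest
for the standard sphere, and it is the subject of this article.

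We write $\Rsec(M)\subset\Rscal(M)$ for the spaces of metrics of positive
sectional and positive scalar curvature on $M$, with the $C^\infty$ topology.
The round metric $g_0$ is the base point for $M=S^n$. If $n+k+1=4\ell$, the
index difference of Hitchin \cite{H} and Gromov and Lawson \cite{GL2} is a map
$$\ind:\pi_k(\Rscal(S^n))\longrightarrow\Z ,$$
which is a homomorphism for $k\ge1$. We recall it in section 4. Hanke, Schick
and Steimle \cite{HSS} proved that it is nonzero for $n$ large compared with
$k$, and Botvinnik, Ebert and Randal-Williams \cite{BERW} proved this for all
$n\ge6$. Their metrics come from surgery, which gives no control of sectional
curvature. We show that the theorem of Hanke, Schick and Steimle for spheres
nevertheless holds in positive sectional curvature.

\begin{Theorem}\label{main}
Let $n+k+1\equiv0\bmod 4$. The map $\ind:\pi_k(\Rsec(S^n))\to\Z$ has infinite
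image in each of the following cases.
\begin{enumerate}
\item $n\ge6$ and $k\le3$.
\item $k$ is arbitrary and $n\ge n_0(k)$, where $n_0(k)$ depends only on $k$.
\end{enumerate}
For $(n,k)=(6,1)$ and $(7,0)$ the map is onto.
\end{Theorem}

The first case applies to every sphere of dimension at least six, for exactly
one value of $k$. In degree zero we obtain the following.

\begin{Corollary}\label{moduli}
The moduli space $\Rsec(M)/\Diff(M)$ has infinitely many path components if
$M=S^{4\ell-1}$ with $\ell\ge2$, or if $M$ is any homotopy $7$-sphere. In
particular this holds for each of the bundles $M_{m,1}$.
\end{Corollary}

Recall that the observer moduli space is the quotient by the diffeomorphisms
which fix a given point and its tangent space.

\begin{Corollary}\label{higher}
Let $n$ and $k\ge1$ be as in Theorem \ref{main}. There is an element of
$\pi_k(\Rsec(S^n))$ which has infinite order in the $k$-th homotopy and
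homology groups of every space of metrics between $\Rsec(S^n)$ and
$\Rscal(S^n)$. No nonzero multiple of it comes from $\pi_k(\Diff(S^n))$, and it
has infinite order in the $k$-th homotopy group of the observer moduli space.
\end{Corollary}

\begin{Remark}\rm
The higher homotopy classes in spaces of positively curved metrics that we know
from the literature lie in an orbit of the diffeomorphism group. This is so for
the $2$-torsion classes of Crowley, Schick and Steimle \cite{CSS}, and for the
classes of infinite order on projective planes in \cite{KKRW} and \cite{MS}. On
a sphere such classes have $\ind=0$; see section 6. For positive Ricci
curvature, infinitely many components were found by Wraith \cite{W}, and higher
homotopy of the observer moduli space of odd dimensional spheres by Botvinnik,
Walsh and Wraith \cite{BWW}. The case $n=7$ of Corollary \ref{moduli} could also
be approached through the Kreck--Stolz invariants of the metrics in \cite{HLY}.
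\end{Remark}

\section{Outline of proof}

\subsection{A note on conventions}

Throughout, $G$ is the group of unit quaternions with its metric of curvature
one. It acts on $\HH$ by left multiplication and on ${\rm Im}\,\HH$ by
conjugation. If $\alpha$ is the rank four bundle associated with a principal
$G$-bundle, we write its Pontrjagin roots as $t,t$ and orient it so that its
Euler class is $t^2$. The adjoint bundle $\Ad\alpha$ then has the root $2t$.

Cohomology has rational coefficients unless stated otherwise. The
multiplicative classes $\Ah$ and $L$ belong to the series
$\Ah(z)=(z/2)/\sinh(z/2)$ and $L(z)=z/\tanh z$. As in \cite{EK} and \cite{KS} we
use that, for
$$a_\ell=\frac1{4^\ell(4^\ell-2)},$$
the polynomial $\Ah_\ell+a_\ell L_\ell$ does not involve $p_\ell$. The constant
term of a Laurent series in $t$ is denoted by $\CT$. We only need indices up to
sign, so we do not keep track of overall orientations.

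\subsection{Structure of proof}

We construct classes in certain even dimensions, and then trade parameters for
dimensions.

\begin{Proposition}\label{basic}
The homomorphism $\ind:\pi_k(\Rsec(S^n))\to\Z$ is
\begin{enumerate}
\item[{\rm(a)}] onto for $(n,k)=(6,1)$;
\item[{\rm(b)}] nonzero for $(n,k)=(4r,3)$ with $r\ge2$;
\item[{\rm(c)}] nonzero for $(n,k)=(4r+6,4j+1)$ with $j\ge0$ fixed and $r$
sufficiently large.
\end{enumerate}
\end{Proposition}

\begin{Proposition}\label{susp}
Let $n\ge2$ and $k\ge1$. Up to sign, every value of $\ind$ on
$\pi_k(\Rsec(S^n))$ is also a value of $\ind$ on $\pi_{k-1}(\Rsec(S^{n+1}))$.
\end{Proposition}

Theorem \ref{main} follows by applying Proposition \ref{susp} at most three
times: to (a) and (b) for the first case and the last assertion, and to (c) for
the second case.

Proposition \ref{basic} is proved by twisting a linear sphere bundle with a
gauge transformation for a $G$-action on its fibers. Section 3 shows that the
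twisted bundle has positively curved fibers. The twists we use involve only
one or three parameters. To reach high degrees we let the representation of $G$
vary over a further parameter space, in such a way that the underlying vector
bundle stays trivial. The index is computed in section 5 from an orbifold
coboundary. In case (c) its dominant term comes from the orbifold
singularities.

\section{Construction of the metrics}

\subsection{Twisted sphere bundles}

Let $Y$ be a closed manifold. Let $V\to Y$ be a Euclidean vector bundle of rank
$n$ with an orthogonal $G$-action, each fiber being a sum of copies of $\HH$ and
${\rm Im}\,\HH$. Put $S=S(V\oplus\R)$, the union of a northern and a southern
copy of $D(V)$. A {\em twist} is a smooth map
$$\theta:S(V)\longrightarrow G,\qquad \theta(gv)=g\,\theta(v)\,g^{-1}.$$
It defines a principal right $G$-bundle $P\to S$, obtained from two copies of
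$D(V)\times G$ by gluing the northern point $(v,\gamma)$ to the southern point
$(v,\theta(v)\gamma)$. The formula $g\star(v,\gamma)=(gv,g\gamma)$ is compatible
with the gluing. It defines a second free action on $P$, which commutes with
the first. The quotient
$$E_\theta=P/\star$$
is a smooth bundle over $Y$ with a fiberwise $G$-action. The charts
$(v,\gamma)\mapsto\gamma^{-1}v$ identify it with two copies of $D(V)$ glued by
$v\mapsto\theta(v)^{-1}v$. For $Y$ a point this is the description of exotic
spheres developed in \cite{DPR} and \cite{Sp} from the example of Gromoll and
Meyer \cite{GM}.

\begin{Proposition}\label{metrics}
The fibers of $E_\theta\to Y$ carry a smooth family $g_\theta$ of $G$-invariant
metrics of positive sectional curvature. Over a subset of $Y$ on which
$\theta\equiv1$, so that $E_\theta=S$, this family is homotopic to the round
family through positively curved families.
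\end{Proposition}

The idea, a connection metric on $P$ with small fibers of varying radius, is
due to He, Liu and Yau \cite{HLY}. It was applied to other representations in
the papers cited in the introduction. We give a complete proof, since we need
parameters and the last assertion.

\subsection{Proof of Proposition \ref{metrics}}

We work on one fiber of $S\to Y$. All constants can be chosen uniformly, since
$Y$ is compact.

\medskip
\noindent{\em The metric on $P$.} Let $\Lambda\ge1$, to be fixed below. Put
$\delta=1/(10\Lambda)$ and choose $f_0\in(0,1)$ with $6\Lambda f_0^3<\delta$.
Give the fiber a smooth positively curved metric $d\tau^2+f(\tau)^2g_0$, where
$\tau\in[0,\tau_1]$ is the distance from the north pole. Write $s=\tau_1-\tau$.
We require
$$f=\sin s\ \mbox{ for } s\le\pi/2,\qquad
0\le f'\le\delta/2\ \mbox{ where } s\ge\pi/2 \mbox{ and } f\ge f_0 .$$
To obtain such a metric, prescribe $f'^2$ on the northern part as a function of
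$f\in[0,1]$ with negative derivative on $(0,1]$. Take it equal to
$1-{\rm const}\cdot f^2$ near $0$, equal to $1-f^2$ near $1$, and at most
$\delta^2/4$ on $[f_0,1]$.

Choose $\chi:[0,1]\to[0,1]$ with $\chi=1$ on $[0,\delta/2]$, $\chi=0$ on
$[\delta,1]$ and $|\chi'|\le3/\delta$. Choose a nondecreasing function
$\varpi(s)$ equal to $\sin s$ for $s\le\pi/3$ and to $1$ near $\pi/2$. Define
$\psi(\tau)\ge0$ by $\psi(\tau_1)=0$ and
$$\psi'=-\Lambda\chi(f')\ \mbox{ for } s\ge\pi/2,\qquad
\psi'=-\Lambda\varpi(s)\ \mbox{ for } s\le\pi/2 .$$
This is a smooth function on the sphere, constant near the north pole. With
$x_-=\max(-x,0)$ we have, on all of $[0,\tau_1]$,
\begin{equation}\label{profile}
-\frac{f''}f-2f^2(\psi'')_->0,\qquad
\frac{1-f'^2}{f^2}-4f\,(f'\psi')_->0 .
\end{equation}
Indeed, both negative parts vanish for $s\le\pi/2$ and near the north pole. For
$s\ge\pi/2$, the function $\psi''$ is nonzero only where $f<f_0$, and there
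$|\psi''|\le3\Lambda|f''|/\delta$. Also $\psi'$ is nonzero only where
$f'\le\delta$, and there $|f'\psi'|\le1/10$.

Extend $\theta$ radially. Let $\omega$ be the connection on $P$ which is
trivial in the northern trivialization over $\{s\ge\pi/3\}$, and which has the
potential $-\chi_1(s)\,d\theta\,\theta^{-1}$ in the southern trivialization.
Here $\chi_1$ is a cutoff function, zero near $s=0$ and one for $s\ge\pi/3$.
This connection is $\star$-invariant and does not depend on $\Lambda$. For a
large constant $T$ we give $P$ the metric
$$d\tau^2+f^2g_0+\rho^2|\omega|^2,\qquad \rho=(T+\psi)^{-1/2}.$$
It is invariant under both actions, and
\begin{equation}\label{hess}
d\log\rho=-\tfrac12\rho^2d\psi,\qquad
-\rho^{-1}\Hess\rho=\tfrac12\rho^2\Hess\psi-\tfrac34\rho^4\,d\psi^2 .
\end{equation}
By O'Neill's formula it suffices to show that all planes orthogonal to the
$\star$-orbits have positive curvature.

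\medskip
\noindent{\em The region $s\le\pi/3$.} Here we show that every plane is
positively curved. Use an orthonormal frame with indices $i,j,k,l$ horizontal
and $a,b,c$ vertical for $P\to S$. The base has curvature one, and the structure
equations give
$$R_{ijkl}=R^S_{ijkl}+O(\rho^2),\qquad R_{ijka}=O(\rho)(1+|d\log\rho|),$$
$$R_{ijab}=O(1),\qquad R_{iabc}=O(\rho)\,|d\log\rho| .$$
Vertical planes have curvature $\rho^{-2}-|d\log\rho|^2$. On mixed bivectors the
curvature operator is $-\rho^{-1}\Hess\rho\otimes{\rm id}+\Xi+O(\rho^2)$. The
term $\Xi$ is a constant multiple of $\langle\Omega_{ij},[e_a,e_b]\rangle$,
where $\Omega$ is the curvature of $\omega$, so it is skew in each pair of
indices. The implied constants depend only on bounds for $\Omega$ and
$\nabla\Omega$.

Write a decomposable bivector as $\sigma_0+\sigma_1+\sigma_2$ according to
vertical degree. The Pl\"ucker relation gives
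$\Xi(\sigma_1,\sigma_1)=O(|\sigma_0||\sigma_2|)$. In this region
$\Hess\psi=\Lambda\cos s\ge\Lambda/2$. So by (\ref{hess}) there is a constant
$c_0$, independent of $\Lambda$, such that for $T$ large the curvature of the
bivector is at least
$$\tfrac12|\sigma_0|^2+(\tfrac\Lambda5-c_0)\rho^2|\sigma_1|^2
+\tfrac12\rho^{-2}|\sigma_2|^2
-c_0\big(\rho|\sigma_0||\sigma_1|+|\sigma_0||\sigma_2|
+\rho|\sigma_1||\sigma_2|\big).$$
We fix $\Lambda>5(c_0+4c_0^2)$. Then this form is positive definite for $T$
large.

\medskip
\noindent{\em The region $s\ge\pi/3$.} Here $P$ is the doubly warped product
$d\tau^2+f^2g_0+\rho^2g_G$. A unit vector in the Lie algebra of $G$ generates a
Killing field of length at most $2f$ on the base. Hence the vectors orthogonal
to the $\star$-orbit have the form $x\,\partial_\tau+X+\mathcal LX$, where $X$
is tangent to $S^{n-1}$, the vector $\mathcal LX$ is tangent to $G$, and
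$\|\mathcal L\|\le2f/\rho$. For two such vectors, given by $(x_1,X_1)$ and
$(x_2,X_2)$, put $X_3=x_1X_2-x_2X_1$. The curvature of their wedge is
\begin{align*}
&-\frac{f''}f|X_3|^2-\frac{\rho''}\rho|\mathcal LX_3|^2
+\frac{1-f'^2}{f^2}|X_1\wedge X_2|^2\\
&\qquad-\frac{f'\rho'}{f\rho}|X_1\otimes\mathcal LX_2-X_2\otimes\mathcal LX_1|^2
+\frac{1-\rho'^2}{\rho^2}|\mathcal LX_1\wedge\mathcal LX_2|^2 .
\end{align*}
The squared norm in the fourth term is at most
$2\|\mathcal L\|^2|X_1\wedge X_2|^2$. By (\ref{hess}), for $T$ large the sum is
at least
$$\Big(-\frac{f''}f-2f^2(\psi'')_--3f^2\rho^2\psi'^2\Big)|X_3|^2
+\Big(\frac{1-f'^2}{f^2}-4f(f'\psi')_-\Big)|X_1\wedge X_2|^2 .$$
By (\ref{profile}) this is positive for independent vectors when $T$ is large.
Near the north pole $\rho$ is constant, and positivity is clear at the pole
itself. This proves the first assertion.

If $\theta\equiv1$ the connection is trivial, and the last estimate applies on
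the whole sphere. It remains valid as $\psi$ is scaled down to zero. We may then
let the constant $\rho$ tend to infinity, which deforms the quotient metric to
$d\tau^2+f^2g_0$. Finally, rescale so that $\tau_1=\pi$ and interpolate linearly
between $f$ and $\sin\tau$. All these metrics are positively curved. \qed

\subsection{Suspension}

The next lemma uses the familiar device of changing the cross section of a
narrow cone slowly on a logarithmic scale; compare \cite{CN}.

\begin{Lemma}\label{neck}
Let $g_s$, $0\le s\le1$, be a smooth path in $\Rsec(S^n)$ which equals $g_0$
near $s=0$ and $\varphi^*g_0$ near $s=1$, for a diffeomorphism $\varphi$. Then
$D^{n+1}\cup_\varphi D^{n+1}$ has a positively curved metric of the form
$d\tau^2+f(\tau)^2g_{s(\tau)}$. The functions $f(\tau)$ and $s(\tau)$ can be
chosen uniformly for a compact family of paths.
\end{Lemma}

\pf For small $\epsilon,\eta>0$ put $f=\epsilon\sqrt\tau$ and $s=\eta\log\tau$
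on $[1,e^{1/\eta}]$. The shape operator of the level sets is
$(\frac12+O(\eta))/\tau$. The radial curvature operator is
$(\frac14+O(\eta))/\tau^2$, and the Codazzi terms are $O(\eta/(f\tau))$. If
$\kappa_0>0$ is a lower bound for the curvature of the $g_s$, the tangential
sectional curvatures are at least $(\kappa_0-O(\epsilon^2))/f^2$. So for
orthonormal tangential vectors $X_1,X_2$, the curvature of
$(X_1+x\,\partial_\tau)\wedge X_2$ is at least
$$\frac{\kappa_0}{2f^2}+\frac{x^2}{8\tau^2}-\frac{O(\eta)|x|}{f\tau}>0 ,$$
and $\partial_\tau\wedge X_2$ is positively curved as well. Outside the interval
keep $s$ constant, so that the cross sections are round. Extend $f$ to a
strictly concave function which closes up both ends smoothly with positive
curvature. \qed

\section{The invariant $\ind$}

\subsection{Definition}

Let $Y$ be a closed stably framed $k$-manifold, $n+k+1=4\ell$, and let
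$g:Y\to\Rscal(S^n)$ be smooth. Consider a metric on $S^n\times Y$ with fibers
$g_y$ for which the projection to $Y$ is a Riemannian submersion. After the base
is scaled up sufficiently it has positive scalar curvature, and any two metrics
obtained in this way are isotopic through such metrics. Extend it over
$D^{n+1}\times Y$, as a product near the boundary. We let $\ind(g)$ be the
Atiyah--Patodi--Singer index of the Dirac operator of this extension. It vanishes
for the round family.

We use the standard properties of this index \cite{APS}, \cite{GL2}. It is
additive under gluing along boundaries of positive scalar curvature. It is
unchanged by isotopies of the boundary metric through such metrics. It vanishes
on a piece of positive scalar curvature, also if that piece has orbifold points
in its interior.

\begin{Lemma}\label{homology}
The number $\ind(g)$ is a linear function of $g_*[Y]\in H_k(\Rscal(S^n);\Q)$.
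\end{Lemma}

\pf If $g$ extends over a framed manifold $Y_1$ with boundary $Y$, then
$S^n\times Y_1$ has positive scalar curvature. Hence $\ind(g)$ is the
$\Ah$-genus of $\partial(D^{n+1}\times Y_1)$, which is zero. So $\ind$ is a
homomorphism on framed bordism, and framed bordism is rationally homology. \qed

In particular the framing and the spin structure of $Y$ play no role.

\medskip
\noindent{\bf Proof of Proposition \ref{susp}.} Represent a class in
$\pi_k(\Rsec(S^n))$ by a family of loops $g_{y,s}$, $y\in S^{k-1}$, which is
constant over the base point. Lemma \ref{neck} turns it into a family on
$S^{n+1}$ over $S^{k-1}$. Over the base point the metric is rotationally
symmetric, so it is joined to $g_0$ as in section 3.2.

The two polar caps are rotationally symmetric and do not depend on $y$. Join
them by a rotationally symmetric Gromov--Lawson handle \cite{GL1}. The trace of
this surgery has positive scalar curvature, with a metric which is a product
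near its boundary and away from the caps \cite{Ga}. Attaching the trace to
$D^{n+2}\times S^{k-1}$ gives $D^{n+1}\times S^1\times S^{k-1}$ and does not
change the index. The new boundary metric is
$d\tau^2+F(\tau)^2g_{y,s(\tau)}$ plus a large metric on $S^{k-1}$.

Now replace $d\tau^2$ by $\lambda^{-1}d\tau^2$ with $0<\lambda\le1$. The scalar
curvature is an affine function of $\lambda$. It is positive at $\lambda=1$ and
at $\lambda=0$, so it stays positive. For small $\lambda$ we have a metric
defining the index of the family $F^2g_{y,s}$ over $S^1\times S^{k-1}$. This
family is homotopic to $g_{y,s}$, and Lemma \ref{homology} completes the proof.
\qed

\subsection{Invariant metrics}

For a $G$-invariant metric $h$, let $h_t$ denote its Cheeger deformation. It is
the quotient of $h+t^{-1}g_G$ by the diagonal action. The first part of the next
lemma is the theorem of Lawson and Yau \cite{LY}, in the form proved in
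\cite{CSSp}. We include the argument because we need it for orbifolds.

\begin{Lemma}\label{cheeger}
\begin{enumerate}
\item If $G$ acts isometrically and nontrivially on a compact connected
Riemannian orbifold $(W,h)$, then $h_t$ has positive scalar curvature for $t$
large.
\item Let $n\ge5$, and let $h$ be an invariant submersion metric on
$E_\theta\to Y$ with positively curved fibers. If the base is scaled up
sufficiently, then $h_t$ has positive scalar curvature for all $t\ge0$.
\end{enumerate}
\end{Lemma}

\pf At a given point let $v_1,v_2,v_3$ be an orthonormal basis of the Lie
algebra whose Killing fields $v_i^*$ are orthogonal, with squared lengths
$\lambda_1\ge\lambda_2\ge\lambda_3$. Complete the nonzero $v_i^*$, after
normalizing, to an $h$-orthonormal basis $e_i$. For these vectors put
$w_i=(1+t\lambda_i)^{-1}$ and $\mu_i=\sqrt{\lambda_i}\,v_i$. For the others put
$w_i=1$ and $\mu_i=0$. M\"uter's formula \cite{Z} gives
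$${\rm scal}(h_t)=\sum_{i\ne j}w_iw_j\Big(\sec_h(e_i,e_j)
+\frac{t^3}4|[\mu_i,\mu_j]|^2+z_{ij}\Big),$$
where $v^\flat$ is the $1$-form dual to $v^*$ and
$$z_{ij}=\frac{3t}4\max_{|v|=1}
\frac{\big(dv^\flat(e_i,e_j)+t\langle[\mu_i,\mu_j],v\rangle\big)^2}
{1+t|v^*|^2}\ge0 .$$

In the second case the curvature tensor of $h$ is arbitrarily close to that of
the fibers times a flat space. At least two vertical basis vectors have weight
one, so the first terms alone have a positive sum.

In the first case, suppose ${\rm scal}(h_t)$ is bounded above along a sequence
of points with $t\to\infty$. The bracket term for $(i,j)=(1,2)$ is
$t\,(t\lambda_1w_1)(t\lambda_2w_2)$, so $t\lambda_2\to0$. Since
$2v_1=\pm[v_2,v_3]$, we have $\lambda_1=O(\lambda_2)$. Thus all
$t\lambda_i\to0$, all weights tend to one, and the points accumulate at a fixed
point. There $dv^\flat\ne0$ for some $v$, because the action is nontrivial. So
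some $z_{ij}$ grows like $t$, a contradiction. \qed

\section{Computation of the index}

\subsection{Two families of twists}

We take $Y=S^q\times B$, with $V$ pulled back from $B$. Write
$X_V=S(V|_B)/G$, and let $X_V^*\subset X_V$ be the set of orbits with finite
isotropy. In both families below this isotropy lies in $\{\pm1\}$. We specify a
compactly supported class $\zeta\in H^{3-q}_c(X_V^*)$.

\medskip
\noindent{\em Family I.} Let $q=3$, let $B$ be a point, and let $V=\HH^r$ with
$r\ge2$. Then $n=4r$, $k=3$ and $\ell=r+1$. Here $X_V^*=X_V=\HH P^{r-1}$, and we
put $\zeta=1$.

\medskip
\noindent{\em Family II.} Let $q=1$ and $B=(S^2)^{2j}$. Assume that $r=j=0$ or
$r>2j$. Let $U$ be the tensor product of the squares of the Hopf line bundles,
and put $y=c_1(U)$, so that $y^{2j}\ne0$. The class $U-1$ is divisible by two in
$K(B)$. Since $2r\ge\dim B$, there is a complex bundle $C$ of rank $r$ with
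\begin{equation}\label{C}
C=r-\tfrac32(U-1)\in K(B).
\end{equation}
Put
$$V=V_0\oplus V_1,\qquad V_0={\rm Im}\,\HH\otimes_\R U,\qquad
V_1=\HH\otimes_\C C .$$
Then $n=4r+6$, $k=4j+1$ and $\ell=r+j+2$. The underlying real bundle is
$3U\oplus2C$. It is stably trivial by (\ref{C}), and so it is trivial, as
$n>\dim B$. We fix an orthogonal trivialization.

The group $G$ acts freely off $V_0$. A vector in $V_0$ is a linear map from a
plane to ${\rm Im}\,\HH$. Its isotropy group is $\{\pm1\}$ if it has rank two,
and a circle if it has rank one. Taking Gram matrices identifies $X_0=S(V_0)/G$
with the disc bundle of $U^2$, and $X_V^*$ with $X_V\setminus\partial X_0$. Over
the interior of $X_0$, polar decomposition identifies the adjoint bundle with
$U\oplus\R$.

The complement $X_V\setminus X_0$ is a rank six vector bundle over $S(V_1)/G$,
so $H^i(X_V,X_0;\Z)=0$ for $i<6$. The Thom class of $(X_0,\partial X_0)$
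therefore extends uniquely to a class $\zeta\in H^2(X_V,\partial X_0;\Z)$.

\medskip
The center of $G$ acts trivially by conjugation. So over $S^q\times X_V^*$ a
twist is a section of a bundle of groups isomorphic to $G$, the fiberwise
compactification of the adjoint bundle. Let ${\rm Th}$ be its Thom class,
supported near $-1$, and let $\iota_q$ generate $H^q(S^q;\Z)$. We say that
$\theta$ has {\em degree} $d$ if $\theta=1$ over $\{*\}\times B$ and near all
orbits of infinite isotropy, and
$$\theta^*{\rm Th}=d\;\iota_q\cup\zeta .$$

\begin{Lemma}\label{exist}
In both families there is a twist of some degree $d\ne0$ such that $E_\theta$
has a trivialization extending the linear one over $\{*\}\times B$. For $n=6$
there is a twist of degree one, and its pullback under the $28$-fold covering of
$S^1$ has such a trivialization.
\end{Lemma}

\pf There is a section over the relative $4$-skeleton with primary difference
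$\iota_q\cup\zeta$ from the section $1$. The further obstructions have
coefficients in the finite groups $\pi_i(S^3)$, $i>3$. Replacing a section by
its $N$-th power multiplies the obstruction by $N$. After finitely many such
steps we obtain a section of nonzero degree, which we smooth equivariantly. For
$n=6$ the base has dimension three and there is no obstruction.

The northern disc bundle in $E_\theta$ is trivial. So $E_\theta$, with its
trivialization over $\{*\}\times B$, is classified by an element of the group
$[B,\Omega^qB\Diff_\partial(D^n)]$. Kupers and Randal-Williams
\cite[Theorem A]{KRW} proved that $\pi_i(B\Diff_\partial(D^n))$ is a torsion
group for even $n\ge6$ and $0<i<n-1$. In the stable range this goes back to
Farrell and Hsiang \cite{FH}. Since $k<n-1$, our element has finite order $N$.
Pull $\theta$ back by a based map $S^q\to S^q$ of degree $N$. This multiplies
its degree by $N$ and makes the bundle trivial. For $n=6$ the group is
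$\pi_0(\Diff_\partial(D^6))\cong\Theta_7\cong\Z_{28}$ by \cite{Ce} and \cite{KM}.
\qed

For such a twist, Proposition \ref{metrics} gives a map
$g_\theta:S^q\times B\to\Rsec(S^n)$. After a homotopy it sends $\{*\}\times B$
to $g_0$. It then factors through the suspension $\Sigma^q(B_+)$, which is
homotopy equivalent to a wedge of spheres. By Lemma \ref{homology}, its
restriction to the top sphere is an element of $\pi_k(\Rsec(S^n))$ with index
$\ind(g_\theta)$. It remains to compute this number.

\subsection{A coboundary}

Let $K\subset S$ be a small invariant regular neighborhood of the points with
infinite isotropy, so that $\theta=1$ on $K\cap S(V)$. It contains both poles of
each fiber. Over $K$ the bundle $P_1=P$ agrees with $P_0=S\times G$.

Let $G\times G$ act on $P_i\times D^4$. The first factor acts on $P_i$ by
$\star$, and the second acts by $g(p,z)=(pg^{-1},gz)$. Delete the interior of
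$K\times G\times\{|z|\le\frac12\}$, round the corners and divide by $G\times G$.
The result is a compact orbifold $W_i$. Its boundary consists of $P_i/\star$, at
$|z|=1$, and a second part which is the same for $i=0,1$. Gluing along the
second part gives an orbifold
$$W=W_1\cup-W_0,\qquad \partial W=E_\theta\sqcup-S .$$
Both boundary components are identified with $S^n\times Y$, and we put
$$Z=(D^{n+1}\times Y)\cup W\cup(D^{n+1}\times Y).$$

Let $\alpha$ and $\beta$ be the rank four orbibundles on $W$ associated with the
first and second factor of $G\times G$. Let $V_\alpha$ be the orbibundle
associated with $V$ by the first factor. Since $Y$ is stably parallelizable,
there is a stable isomorphism
\begin{equation}\label{tangent}
TW\oplus\Ad\alpha\cong V_\alpha\oplus\beta .
\end{equation}
The group $G$ is simply connected, and in Family II the determinant of the
complex bundle $V_\alpha$ is a square. Hence $W$ is spin, and so is $Z$.

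The coordinate $z$ is a section of $\beta$. Its zero set is the double $DX$ of
the orbifold $X=(S\setminus{\rm int}\,K)/G$. In Family I, $W$ is a manifold. In
Family II its singular set $\Delta$ is the part of $DX$ lying over
$S(V_0\oplus\R)$. This is a connected manifold of dimension $4j+4$. The local
group is $\{\pm1\}$, acting by $-1$ on the normal bundle
$\beta\oplus(V_1)_\alpha$.

\begin{Lemma}\label{closed}
The index of the Dirac operator on $Z$ is $\pm\ind(g_\theta)$.
\end{Lemma}

\pf Right multiplication on $D^4$ defines a $G$-action on $W$ which extends the
actions on $E_\theta$ and $S$. On these two manifolds choose invariant
submersion metrics as in Lemma \ref{cheeger}(2), with fibers $g_\theta$ and
$g_0$ respectively. Extend them to an invariant metric on $W$ which is a product
near the boundary. By Lemma \ref{cheeger}, a Cheeger deformation gives $W$
positive scalar curvature, and it changes the boundary metrics by isotopies
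through metrics of positive scalar curvature. So $W$ contributes zero to the
index, and the two caps contribute $\pm\ind(g_\theta)$ and zero. \qed

Let $z_i$ denote the Pontrjagin roots of the normal bundle of $\Delta$.
Kawasaki's index theorem \cite{Ka} expresses the index of the Dirac operator and
the signature as $\int_Z\Ah\pm\frac12T_D$ and $\int_ZL\pm\frac12T_L$, where
$$T_D=\int_\Delta\Ah(\Delta)\prod_i\frac1{2\cosh(z_i/2)},\qquad
T_L=\int_\Delta L(\Delta)\prod_i\tanh z_i .$$
Therefore
\begin{equation}\label{kawasaki}
\pm\ind(g_\theta)=\int_Z(\Ah_\ell+a_\ell L_\ell)\pm\tfrac12T_D
\pm\tfrac12a_\ell T_L-a_\ell\,{\rm sign}(Z).
\end{equation}
The orbifold $Z$ is glued from pieces which do not depend on $\theta$. By the
Mayer--Vietoris sequence its signature is bounded independently of $\theta$.
Goette \cite{Goe} computes Eells--Kuiper invariants of Seifert fibrations by
an analytic formula of a similar shape.

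\subsection{The characteristic numbers}

Put $u=e(\alpha)=t^2$ and $v=e(\beta)$. The bundles $\alpha$ and $\beta$ agree
on $W_0$ and over $K$. On $W_1$ they differ by the clutching function $\theta$
along the equator. Hence $v-u$ is the pullback of a class
$c\in H^4(X,\partial X)$, extended by zero, and
$$c=\pm d\;\iota_q\cup\iota\cup\zeta ,$$
where $\iota$ generates the compactly supported cohomology of the
$\tau$-interval. In other words $c$ is the suspension of $\pm\theta^*{\rm Th}$.
To see this, note that in the universal case the relative cohomology in degree
four has rank one, so it suffices to check a single fiber. We have $c^2=0$. For
a polynomial $f(u)$ with coefficients in $H^*(B)$ we define the orbifold
integral
$$I(f)=\int_Xc\,f(u).$$

The class $v$ vanishes on $\partial W$, because $\beta$ has a nowhere zero
section there. The class $c'=\iota\cup\zeta$ vanishes on $E_\theta$, because it
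has degree less than $n$ and vanishes on the section of north poles. So $c$ and
$u$ also vanish on $\partial W$. A product containing two factors which vanish
on $\partial W$ has a well defined integral $\langle\,\cdot\,\rangle$ over $W$,
obtained by lifting either factor to $H^*(W,\partial W)$.

\begin{Lemma}\label{monomial}
For $a+b\ge2$ and $\varphi\in H^*(B)$ we have
$\langle u^av^b\varphi\rangle=(b-1)\,I(u^{a+b-2}\varphi)$.
\end{Lemma}

\pf If $b\ge1$, lift one factor $v$ to the Thom class of $DX$. This gives
$\int_{DX}u^a(u+c)^{b-1}\varphi$. The terms without $c$ cancel between the two
halves of $DX$, and the claim follows.

If $b=0$, write $u^a=u^{a-2}(v^2-2vc+c^2)$. The first two terms contribute
$I(u^{a-2}\varphi)$ and $-2I(u^{a-2}\varphi)$. For the third, lift $c$ to a
multiple of $\iota_q$ times a lift of $c'$. The contribution is zero because
$\iota_q^2=0$. \qed

By (\ref{tangent}) the Pontrjagin classes of $W$ are polynomials in $u$ and $v$
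over $H^*(B)$. They vanish for $u=v=0$, since $V$ is trivial as a real bundle.
The polynomial $\mathcal F(u,v)=(\Ah_\ell+a_\ell L_\ell)(W)$ is decomposable in
the Pontrjagin classes, so it lies in the ideal $(u,v)^2$. The Pontrjagin
classes of the caps vanish, and Lemma \ref{monomial} gives
\begin{equation}\label{derivative}
\int_Z(\Ah_\ell+a_\ell L_\ell)
=I\Big(\frac\partial{\partial v}\frac{\mathcal F(u,v)}v\Big|_{v=u}\Big).
\end{equation}
At $v=u=t^2$ we have
\begin{equation}\label{kernels}
-\frac\partial{\partial v}\frac{\Ah(\beta)}v
=\frac{\cosh(t/2)}{8t\sinh^3(t/2)},\qquad
-\frac\partial{\partial v}\frac{L(\beta)}v=\frac{\cosh t}{t\sinh^3t}.
\end{equation}
Below we express $I$ as a constant term. This extends it linearly to Laurent
series, so we may treat $\Ah$ and $L$ separately. The constant term
automatically selects the components of degree $4\ell$.

\medskip
\noindent{\em Family I.} Here $I(f)=\pm d\,\CT(t^{2-2r}f)$, and $V_\alpha$ has
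$2r$ roots equal to $t$. By (\ref{tangent}) and (\ref{kernels}), the number
(\ref{derivative}) is $\pm d\,\kappa$ with
\begin{equation}\label{kappaI}
\kappa=\CT\frac{\cosh^2(t/2)}{(2\sinh(t/2))^{2r+2}}
+a_\ell\,\CT\frac{\coth^{2r+2}t}{\cosh2t}.
\end{equation}

\medskip
\noindent{\em Family II.} The roots of $V_\alpha$ are $y$, $y\pm2t$ and
$w_i\pm t$, where the $w_i$ are the Chern roots of $C$. Up to sign, the Euler
class of $(V_1)_\alpha$ is the monic polynomial $e(u)=\prod_i(u-w_i^2)$.

We evaluate $I$ by division by $e$. The fibers of $X_V\to B$ have dimension
$4r+2$, so $I(u^a\varphi)=0$ for $a<r$. The suborbifold $X_0$ is the transverse
zero set of a section of $(V_1)_\alpha$. It has generic isotropy of order two,
and $u=y^2/4$ on its interior. Hence $I(ef)=\pm\frac d2\int_Bf(y^2/4)$. Together
these two facts give
$$I(f)=\pm\frac d2\int_B\CT\frac{t^2f}{(t^2-y^2/4)\,e(t^2)},$$
where the denominator is expanded in the nilpotent classes $y$ and $w_i$.

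By (\ref{C}), a multiplicative class with series $F$ has the value
$F(0)^r(F(0)/F(y))^{3/2}$ on $C$. Using (\ref{tangent}) and (\ref{kernels}), we
find that (\ref{derivative}) equals $\pm\frac d2\int_B\CT(\Phi_D+a_\ell\Phi_L)$,
where
\begin{align*}
\Phi_D&=\frac{\Ah(y)\coth^2(t/2)}{4\,(\sinh^2t-\sinh^2(y/2))}\;
\frac1{(2\sinh(t/2))^{2r}}
\Big(1-\frac{\sinh^2(y/2)}{\sinh^2(t/2)}\Big)^{3/2},\\[4pt]
\Phi_L&=2L(y)\coth(2t+y)\coth(2t-y)\,\frac{\tanh2t\,\cosh t}{\sinh^3t}\\
&\qquad\times\coth^{2r}t\,
\Big(\frac{\coth^2t}{\coth(t+y)\coth(t-y)}\Big)^{3/2}.
\end{align*}

On $\Delta$ we have $u=y^2/4$ and $v=u+c$, and $T\Delta$ has the single root
$2y$. Again only the terms linear in $c$ contribute. Differentiating
$(2\cosh(\sqrt v/2))^{-2}$ gives $T_D=\pm d\int_B\Psi$ with
$$\Psi=\frac{\tanh(y/4)}{4\sinh y\,\cosh^2(y/4)}\;
\frac{(1+4\sinh^2(y/4))^{3/2}}{(2\cosh(y/4))^{2r}} .$$
If $r>j$, then $T_L=0$, because the rank of the normal bundle exceeds
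$\dim\Delta$. If $r=j=0$, then $T_L=\pm d$. Let $\epsilon=0$ in the first case
and $\epsilon=1$ in the second, and put
\begin{equation}\label{kappaII}
\kappa=\frac12\int_B\big(\CT(\Phi_D+a_\ell\Phi_L)\pm\Psi\pm a_\ell\epsilon\big),
\end{equation}
with the two signs determined by (\ref{kawasaki}).

In both families $\ind(g_\theta)$ thus differs from $\pm d\kappa$ by a bounded
amount. Pulling back by a map of $S^q$ of degree $N$ multiplies both $d$ and
$\ind(g_\theta)$ by $N$. Letting $N\to\infty$, we conclude that
\begin{equation}\label{result}
\ind(g_\theta)=\pm d\,\kappa
\end{equation}
for a suitable choice of the signs in (\ref{kappaII}). The arguments below do
not require us to know these signs in advance.

\subsection{Proof of Proposition \ref{basic}}

\noindent{\em Case} (a). Take Family II with $r=j=0$. Then $a_2=1/224$,
$\Psi=1/16$ and
$$\CT\Phi_D=\CT\frac1{(2\sinh(t/2))^4}=\frac{11}{720},\qquad
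\CT\Phi_L=\CT\frac{\cosh2t}{\sinh^4t}=-\frac{19}{45}.$$
So $\kappa=(3\pm14\pm1)/448$. By Lemma \ref{exist} we may take $d=28$, and then
$28\kappa=(3\pm14\pm1)/16$ must be an integer. The only possibility is
\begin{equation}\label{28}
\kappa=\frac{3+14-1}{448}=\frac1{28}.
\end{equation}
Hence $\ind(g_\theta)=\pm1$.

\medskip
\noindent{\em Case} (b). Take Family I. The constant term of a function $\Phi$
is the residue of $\Phi(t)\,dt/t$ at zero. For the first term of (\ref{kappaI})
move the contour to the lines ${\rm Im}\,t=\pm\pi$. By periodicity the absolute
value of this term is $4^{-\ell}J_r$, where
$$J_r=\int_{-\infty}^\infty\frac{\tanh^2(x/2)}{\cosh^{2r}(x/2)}\,
\frac{dx}{\pi^2+x^2}.$$
Let $m_r$ be the same integral without the factor $(\pi^2+x^2)^{-1}$. Then
$m_1=4/3$ and $m_{r+1}=\frac{2r}{2r+3}m_r$. For $r=1$ the constant term is
$-1/180$, so $J_1=4/45=m_1/15$. The functions $\cosh^{2-2r}(x/2)$ and
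$(\pi^2+x^2)^{-1}$ both decrease in $|x|$. Chebyshev's integral inequality
therefore gives $J_r\ge m_r/15$.

For the second constant term move the contour to ${\rm Im}\,t=\pm\pi/2$. We
cross simple poles at $\pm i\pi/4$, whose residues have absolute value $2/\pi$.
On the two lines $|\coth t|\le1$, and they contribute at most $1/\pi$ in total.
So this constant term has absolute value at most $5/\pi<8/5$, and
$$4^\ell|\kappa|\ge\frac{m_r}{15}-\frac8{5\,(4^{r+1}-2)} .$$
For $r=2$ the right side is $\frac8{225}-\frac8{310}>0$. When $r\ge2$ increases
by one, the first term is multiplied by at least $4/7$ and the second by less
than $1/4$. Hence $\kappa\ne0$ for all $r\ge2$.

\medskip
\noindent{\em Case} (c). Take Family II, fix $j$ and let $r\to\infty$. Since
$y^{2j}\ne0$, we must compare the coefficients of $y^{2j}$ in (\ref{kappaII}).

We have $\Psi=4^{-r}\Psi_0(y)\cosh^{-2r}(y/4)$, where $\Psi_0$ is even,
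independent of $r$, and $\Psi_0(0)=1/16$. So the coefficient of $y^{2j}$ in
$\Psi$ is
\begin{equation}\label{dominant}
4^{-r}\Big(\frac{(-r)^j}{16^{j+1}\,j!}+O(r^{j-1})\Big).
\end{equation}

The coefficient of $y^{2j}$ in $\Phi_D$ is $(2\sinh(t/2))^{-2r}R(t)$, where $R$
is meromorphic and independent of $r$. The function $R$ is bounded as
${\rm Re}\,t\to\pm\infty$, and its poles lie in $i\pi\Z$. At $\pm i\pi$ they
have order at most $2j$, because $\coth^2(t/2)$ has a double zero there. Move
the contour to the lines $t=x\pm i(\pi-r^{-1/2})$. On them $R=O(r^j)$ and
$$|2\sinh(t/2)|^2\ge4\cosh^2(x/2)\cos^2(r^{-1/2}/2).$$
Since $\cos^{-2r}(r^{-1/2}/2)$ is bounded and
$\int\cosh^{-2r}(x/2)\,dx=O(r^{-1/2})$, the constant term is
$O(4^{-r}r^{j-1/2})$.

The coefficient of $y^{2j}$ in $\Phi_L$ is $\coth^{2r}t$ times a function which
is independent of $r$ and holomorphic for $0<|t|<\pi/4$. On the circle
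$|t|=7/10$ we have $|\coth t|^2<3$. As $a_\ell=O(16^{-r})$, this term
contributes $O((3/16)^r)$.

Thus (\ref{dominant}) dominates, and $\kappa\ne0$ for large $r$. In each of the
three cases, Lemma \ref{exist} and (\ref{result}) now give the required class.
\qed

\section{Moduli spaces}

\noindent{\bf Proof of Corollary \ref{moduli}.} The path components of
$\Rsec(M)$ are open. So the path components of the moduli space are the orbits
of $\pi_0(\Diff(M))$ on $\pi_0(\Rsec(M))$. For a homotopy sphere of dimension at
least seven the group $\pi_0(\Diff(M))$ is finite, by \cite{Ce} and \cite{KM}.
It therefore suffices to show that $\pi_0(\Rsec(M))$ is infinite. For
$S^{4\ell-1}$ this is part of Theorem \ref{main}.

Now let $\theta$ be the twist of degree one for $n=6$. The bundle
$E_\theta\to S^1$ has a monodromy $\varphi\in\Diff_\partial(D^6)$, and $g_\theta$
gives a path in $\Rsec(S^6)$ from $g_0$ to $\varphi^*g_0$. If $\varphi^N$ is
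isotopic to the identity relative to the boundary, then $N/28$ is an integer by
(\ref{result}) and (\ref{28}). So $\varphi$ generates $\Theta_7$, and every
homotopy $7$-sphere has the form $M=D^7\cup_{\varphi^i}D^7$.

Fix a path in $\Rsec(S^6)$ from $g_0$ to $(\varphi^i)^*g_0$ and precede it by a
loop of index $N$. Lemma \ref{neck} gives a positively curved metric $g_N$ on
$M$. As in the proof of Proposition \ref{susp}, surgery at the poles and
stretching replace $g_N$ by the corresponding family over $S^1$ on the mapping
torus of $\varphi^i$, without changing relative indices. Two such families
differ only over an arc. By the relative index theorem \cite{GL2}, the index of
the cylinder from $g_N$ to $g_{N'}$ is $\pm(N-N')$. So the $g_N$ lie in distinct
components of $\Rscal(M)$. \qed

\noindent{\bf Proof of Corollary \ref{higher}.} Take a class with nonzero
index. The first assertion follows from Lemma \ref{homology}.

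The index of a class coming from $\pi_k(\Diff(S^n))$ is, up to sign, the
$\Ah$-genus of a smooth $S^n$-bundle over $S^{k+1}$. The rational Pontrjagin
classes $p_i$ of the total space with $i<\ell$ vanish on the fiber, so they come
from the base. Hence all decomposable Pontrjagin numbers vanish. The signature
vanishes as well, so $p_\ell=0$ and the $\Ah$-genus is zero. This proves the
second assertion. The group defining the observer moduli space acts freely and
the quotient map is a fibration \cite{BWW}. The last assertion follows from its
exact sequence. \qed

\section{Remarks on the results}

\subsection{The integer 28}

The formula of \cite{EK} and \cite{CE} gives $\mu(M_{m,1})=m(m+1)/56$, so the
values of $\mu$ on these bundles generate the subgroup $\frac1{28}\Z/\Z$.
Equation (\ref{28}) recovers the generator $1/28$ from the two constant terms
and the two singular contributions. It also shows that every orientation
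preserving diffeomorphism $\varphi$ of $S^6$ preserves the component of $g_0$ in
$\Rsec(S^6)$. Going $28$ times along the path from $g_0$ to $\varphi^*g_0$
constructed in section 6 closes up to a loop of infinite order.

\subsection{Limits of the method}

Formula (\ref{kappaI}) also makes sense for $r=1$, where it gives
$$\kappa=-\frac1{180}+\frac1{224}\cdot\frac{56}{45}=0 .$$
So our twists say nothing about $S^4$ and $S^5$. We have not made $n_0(k)$
explicit, and we do not know whether Theorem \ref{main} holds for all $k$ when
$n\ge6$ is fixed, as it does for scalar curvature \cite{BERW}. Finally, the
construction of section 3 produces only homotopy spheres. It gives no
information about positive curvature on $S^3$-bundles over $S^4$ with Euler class
different from $\pm1$.

\end{document}
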